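# Spectral arcs and spectral regions for the semiclassical non-self-adjoint Dirac operator with analytic amplitude and phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Zakharov–Shabat operator with potential $Ae^{iS/\epsilon}$, where $A$ and $S$ are real analytic and of arbitrary shape. The exponential size of its scattering data is governed by one quantity, the least height of a path in the domain of analyticity. Under a completeness condition, satisfied by the standard meromorphic data, we find the exact exponential rate of the reflection coefficient and prove that the eigenvalues condense on analytic arcs, as $1/\epsilon\to\infty$ along a set of density one. For almost every amplitude analytic in a given strip, the same quantity gives the limiting distribution of the eigenvalues as $\epsilon\to0$. This distribution can have a two-dimensional part, whose density we compute. Analyticity therefore does not confine the eigenvalues to curves.

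## 1. Introduction: Motivation

Consider the focusing nonlinear Schrödinger equation in the semiclassical scaling,
$$
i\epsilon\partial_t\psi+\frac{\epsilon^2}{2}\partial_x^2\psi+|\psi|^2\psi=0,\qquad \psi(x,0)=A(x)e^{iS(x)/\epsilon}.\tag{1.1}
$$
It is solved through the scattering data of a non-self-adjoint Dirac operator [ZS]. Treatments of the limit $\epsilon\to0$ by inverse scattering, such as [KMM] and [TVZ], start from asymptotic formulae for these data. The first question is thus where the eigenvalues lie and how large the reflection coefficient is.

For $S=0$ much is known. Fujiié and Kamvissis [FK] proved, for analytic bell-shaped $A$, that the reflection coefficient is exponentially small and that the eigenvalues obey a Bohr–Sommerfeld rule on the imaginary axis. Hatzizisis and Kamvissis [HK] treated smooth amplitudes. These proofs use real turning points.

When $S''\not\equiv0$ the relevant turning points are complex, and the results known to us concern particular data. Bronski [B] found numerically that for $A=S=\operatorname{sech}2x$ the eigenvalues approach a Y-shaped curve. Miller [M] explained this by a formal WKB theory. Fujiié, Hatzizisis and Kamvissis [FHK] proved Bohr–Sommerfeld conditions for this example, with the geometry of the Stokes curves found numerically. Tovbis and Venakides [TV] solved one family explicitly.

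This work has led to the expectation that analytic data have their eigenvalues on curves. By contrast, small random perturbations that destroy analyticity are known, for many non-self-adjoint operators, to produce a two-dimensional Weyl law [H], [HS].

Our aim is a rule that needs no picture of the Stokes curves, and a decision on whether this expectation is correct. The rule is formula (2.2) below. The expectation is correct when a certain flat metric on the domain of analyticity is complete (Theorem 2.3). It is false for analytic data in general, and it fails for almost every small perturbation, analytic in a thin strip, of a datum with $S''\not\equiv0$ (Theorem 2.5 and Corollary 2.6).

Several ideas come from elsewhere. Melin and Sjöstrand [MS] bounded determinants from above by complex deformations, and our upper bound is of that kind. The link between WKB exponents and the heights of a quadratic differential appears in [KNPS]. Spectral graphs for polynomial Sturm–Liouville problems were described by Shkalikov and Tumanov [ST]. Rotating $\epsilon$ is a familiar device of exact WKB analysis, which we use in the spirit of the theory of completely regular growth [L]. Random coupling at a point where dominant and recessive solutions are exchanged goes back to Hager [H]. Here that coupling takes place on the boundary of the domain of analyticity, and it shows that the upper bound is attained.

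Section 2 contains the assumptions and results, and Section 3 the WKB estimates. Section 4 treats the reflection coefficient. Sections 5 and 6 treat the eigenvalues, first for complete data and then for data in a strip. Section 7 returns to (1.1).

## 2. Assumptions and results

We study
$$
L=\begin{pmatrix} i\epsilon\,\partial_x&-iAe^{iS/\epsilon}\\ -iAe^{-iS/\epsilon}&-i\epsilon\,\partial_x\end{pmatrix}
$$
under the following standing assumption.

**(A1)** $A\not\equiv0$ and $S$ are real on $\mathbb R$, and $A$ is integrable and tends to $0$ at $\pm\infty$. Both extend holomorphically to a simply connected domain $D\supset\mathbb R$, which may have several sheets over the plane.

Put
$$
\chi=\lambda x+\tfrac12S,\qquad \zeta=\chi'=\lambda+\tfrac12S',\qquad Q=\zeta^2+A^2 .
$$
The substitution $u=e^{iS\sigma_3/2\epsilon}v$ turns $Lu=\lambda u$ into
$$
\epsilon v'=Mv,\qquad M=-i\zeta\sigma_3+AJ,\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.\tag{2.1}
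$$
Note that $M^2=-QI$.

The zeros of $Q$ are the *turning points*. The level curves of $\operatorname{Im}\int\sqrt Q\,dx$ are the *Stokes curves*, and their direction is called *horizontal*. A path $\Gamma$ in $D$ has a *length* $\int_\Gamma|Q|^{1/2}|dx|$ and a *height*
$$
h(\Gamma)=\int_\Gamma\big|\operatorname{Im}(\sqrt Q\,dx)\big| .
$$
Let $d(x,y)$ be the infimum of the heights of the paths from $x$ to $y$ in $D$.

A ray $\omega(s)=se^{i\alpha}$, $s\ge0$, in $D$ is *admissible* if $A$ is integrable and tends to $0$ along it, and $|\operatorname{Im}(e^{i\alpha}\zeta)|$ is bounded below for large $s$. Exactly one of $e^{-i\chi/\epsilon}e_1$ and $e^{i\chi/\epsilon}e_2$ then decays along $\omega$. The *Jost solution* $f_\omega$ is the solution of (2.1) asymptotic to it. For two admissible rays set
$$
\ell(\omega,\omega')=\lim_{r\to\infty}\Big(d(\omega(r),\omega'(r))-|\operatorname{Im}\chi(\omega(r))|-|\operatorname{Im}\chi(\omega'(r))|\Big).
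$$
We shall see that the limit exists in $[-\infty,\infty)$.

In the upper half-plane $\mathbb C_+$ the two real half-axes are admissible, and we write
$$
\ell(\lambda)=\lim_{r\to\infty}\big(d(-r,r)-2r\operatorname{Im}\lambda\big),\qquad a(\lambda,\epsilon)=\det(f_{\mathbb R_-},f_{\mathbb R_+}).\tag{2.2}
$$
The eigenvalues $\lambda_j$ of $L$ in $\mathbb C_+$ are the zeros of $a$. We count them with multiplicity and put
$$
\nu_\epsilon=\epsilon\sum_j\delta_{\lambda_j},\qquad \nu=\frac1{2\pi}\Delta\ell .
$$
Convergence of measures is against compactly supported continuous functions on $\mathbb C_+$. A limit holds *in density* if it holds as $1/\epsilon\to\infty$ within a subset of $(0,\infty)$ of density one.

Our first results are deterministic. They assume:

**(A2)** For all $\lambda$ with $\operatorname{Im}\lambda\ge0$, outside a countable set, the metric $|Q|^{1/2}|dx|$ on $D$ is complete.

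**Example 2.1.** Let $A$ and $S'$ be rational functions of $x$, or of $e^{cx}$ with $c>0$, satisfying (A1) on $\mathbb R$. Suppose they have no common simple pole at which $(\operatorname{Res}S')^2+4(\operatorname{Res}A)^2=0$. Then (A2) holds on the universal cover of the plane with the poles removed. This includes the datum of [B], and $A=\operatorname{sech}x$, $S'=-\mu\tanh x$ for $|\mu|\ne2$.

*Proof.* We have $Q=\lambda^2+\lambda S'+(S'^2/4+A^2)$. So at each pole of $A$ or $S'$, the function $Q$ has a pole of order at least two, for all $\lambda$ but at most one. At the ends of the plane, or of the cylinder, $Q$ tends to infinity or to $(\lambda+\text{const})^2$. Hence, for all but finitely many $\lambda$, the metric is complete on the punctured plane or cylinder, and so on its cover. ∎

We begin with the reflection coefficient $R(\lambda,\epsilon)$.

**Theorem 2.2.** Assume (A1) and (A2). Suppose that $D$ contains the sectors $|\arg(\pm x)|\le\alpha$, where $0<\alpha<\pi/2$. Suppose that in these sectors $A=O(|x|^{-1-\tau})$ for some $\tau>0$, and that $S'$ has a limit at infinity in each.

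For real $\lambda$, let $\omega_-$ be the edge of the left sector along which $e^{-i\chi/\epsilon}$ decays, and $\omega_+$ the edge of the right sector along which $e^{i\chi/\epsilon}$ decays. Then, for all real $\lambda$ outside a countable set,
$$
\epsilon\log|R(\lambda,\epsilon)|\longrightarrow \ell(\omega_-,\overline{\omega}_+)-\ell(\omega_-,\omega_+)\quad\text{in density.}
$$

The words "in density" cannot be dropped. For $A=\operatorname{sech}x$ and $S=0$ the limit is $-\pi|\lambda|$, but $R$ vanishes whenever $1/\epsilon$ is an integer.

A shortest path for the metric in (A2) consists of finitely many pieces, which are straight in the coordinate $\int\sqrt Q\,dx$ and meet at turning points [S]. We denote by $Z_j$ the integrals of $\sqrt Q\,dx$ over these pieces.

**Theorem 2.3.** Assume (A1) and (A2).

(i) In density, $\epsilon\log|a|\to\ell$ in $L^1_{\rm loc}(\mathbb C_+)$ and $\nu_\epsilon\to\nu$.

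(ii) There is a closed set $E\subset\mathbb C_+$ of capacity zero, outside which the support of $\nu$ lies in a locally finite union of analytic arcs. Near each point outside $E$, for a suitable large $r$,
$$
\ell(\lambda)=\sum_j|\operatorname{Im}Z_j(\lambda)|-2r\operatorname{Im}\lambda+\int_{|x|>r}\big(|\operatorname{Im}\sqrt Q|-\operatorname{Im}\lambda\big)\,dx,\tag{2.3}
$$
where the $Z_j$ belong to a shortest path from $-r$ to $r$.

(iii) Suppose that no integral of $\sqrt Q\,dx$ between two distinct turning points in $D$ is a real constant as a function of $\lambda$. Then (i) holds as $\epsilon\to0$ without restriction. Moreover, the arcs can be chosen so that every limit point of eigenvalues in $\mathbb C_+\setminus E$ lies on them.

**Remark 2.4.** Where a single $Z_j$ in (2.3) crosses the real axis, $\nu=\pi^{-1}|dZ_j|$. This is the Bohr–Sommerfeld density. The shortest path selects the pair of complex turning points to which it refers.

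Now let $D=\{|\operatorname{Im}x|<\rho\}$. Let $\mathcal B$ be the space of functions that are holomorphic in $D$, of class $C^2$ in $\overline D$ and real on $\mathbb R$, with
$$
\|A\|=\sup_D\,(1+|x|)^2(|A|+|A'|+|A''|)<\infty .
$$

**(A3)** $A\in\mathcal B$, $S'$ is of class $C^2$ in $\overline D$, and $\operatorname{Im}S'\to0$ at infinity in $D$.

With independent Brownian motions $W_1,W_2$, define the Gaussian function
$$
G(x)=e^{-x^2}\int_0^\infty\frac{e^{-\rho k}}{(1+k)^4}\big(\cos kx\,dW_1(k)+\sin kx\,dW_2(k)\big).
$$
Almost surely it lies in a fixed separable subspace of $\mathcal B$. We say that a property holds for *almost every* $A\in\mathcal B$ if it holds almost surely for $A_0+\eta G$, for every $A_0\in\mathcal B$ and $\eta>0$. Such amplitudes are dense in $\mathcal B$, and they do not depend on $\epsilon$.

A point $x_*\in\partial D$ is a *contact* if two conditions hold. First, $Q(x_*)>0$. Second, with the branch for which $\operatorname{Im}\int\sqrt Q\,dx$ increases in the outward direction, this function has a non-degenerate minimum at $x_*$ along $\partial D$. The Stokes curve through a contact touches the boundary from inside.

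A piecewise $C^1$ path in $\overline D$ that avoids the turning points is *taut* if it crosses the Stokes curves transversally, except at finitely many contacts, near which it runs along $\partial D$. We call $\lambda$ *regular* if some taut path joins $-\infty$ to $+\infty$ and follows the real axis outside a compact set.

**Theorem 2.5.** Fix $S$ as in (A3). For almost every $A\in\mathcal B$ the following hold.

(i) As $\epsilon\to0$, $\epsilon\log|a|\to\ell$ in $L^1_{\rm loc}(\mathbb C_+)$ and $\nu_\epsilon\to\nu$.

(ii) The regular points form an open set of full measure in $\mathbb C_+$. On this set $\nu$ has the continuous density
$$
\frac{d\nu}{d^2\lambda}=\frac2\pi\sum_{x_*}\frac{|\zeta(x_*)|^2}{\sqrt{Q(x_*)}\;|\operatorname{Im}Q'(x_*)|},\tag{2.4}
$$
where the sum is over the contacts of the taut path and the square root is positive.

Each term of (2.4) is the density of the image of $dx\,dk/\pi$ under the relation $Q(x,\lambda)=k^2$, with $k>0$ and $x\in\partial D$. It is thus a Weyl law for a phase space shifted to the boundary of the strip.

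**Corollary 2.6.** Let $A_0\not\equiv0$ and $S$ satisfy (A3) in some strip, with $S''\not\equiv0$. For every sufficiently small $\rho$, and almost every $A$ in a neighbourhood of $A_0$ in $\mathcal B$, there is a disc in $\mathbb C_+$ on which $\nu$ has a positive continuous density. For all small $\epsilon$, each smaller disc contains at least $c/\epsilon$ eigenvalues, where $c>0$ depends on that disc.

## 3. WKB method for the Zakharov–Shabat system

Put $N=1/\epsilon$, and allow $N$ to be complex. Let $T(x,y)$ be the transfer matrix of $v'=NMv$ from $x$ to $y$. It is entire in $N$, has determinant one, and does not depend on the path.

Write $h_N(\Gamma)=\int_\Gamma|\operatorname{Im}(N\sqrt Q\,dx)|$. A path is *progressive* for $N$ if it avoids the turning points and $\operatorname{Im}(N\int\sqrt Q\,dx)$ is monotone along it. When $N$ is not mentioned, it is positive.

**Lemma 3.1.** Let $\Gamma$ be a rectifiable path from $x$ to $y$ that avoids the turning points. There is a matrix $P$ along $\Gamma$, independent of $N$, with $\det P=1$ and $P^{-1}MP=i\sqrt Q\,\sigma_3$, such that for large $|N|$
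$$
T(x,y)=P(y)\Big(e^{iN\sigma_3\int_\Gamma\sqrt Q\,dx}+O\big(|N|^{-1}e^{h_N(\Gamma)}\big)\Big)P(x)^{-1}.\tag{3.1}
$$
The constants depend only on $C^2$ bounds for $M$, a lower bound for $|Q|$, and the Euclidean length of $\Gamma$.

*Proof.* Scale the columns of $P$ so that $B=P^{-1}P'$ is off-diagonal. Let $B_1$ be the off-diagonal solution of $i\sqrt Q\,[\sigma_3,B_1]=B$. The substitution $v=P(I+N^{-1}B_1)w$ gives
$$
w'=\big(iN\sqrt Q\,\sigma_3+O(|N|^{-1})\big)w .
$$
Duhamel's formula and Gronwall's inequality now give (3.1). ∎

It follows that
$$
\|T(x,y)\|\le Ce^{h_N(\Gamma)},\qquad\text{and}\qquad \|T(x,y)\|\asymp e^{h_N(\Gamma)}\ \text{ if }\Gamma\text{ is progressive}.\tag{3.2}
$$
A path can be moved off the turning points with an arbitrarily small change of height. Hence, for $x$ and $y$ that are not turning points,
$$
\limsup_{\epsilon\to0}\ \epsilon\log\|T(x,y)\|\le d(x,y).\tag{3.3}
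$$

We next pass from transfer matrices to Jost solutions. Let $\omega,\omega'$ be admissible rays and put
$$
W=\det(f_\omega,f_{\omega'}),\qquad T_r=T(\omega(r),\omega'(r)),\qquad d_r=d(\omega(r),\omega'(r)).
$$
Take $r$ so large that $|A|\le\frac14|\operatorname{Im}(e^{i\alpha}\zeta)|$ for $s\ge r$ on both rays. There $|\sqrt Q-\zeta|\le|A|/4$ for one branch of the root. So these tails are progressive, and each piece of unit Euclidean length has height at least some $c_0>0$. Define
$$
\kappa_\omega(r)=-|\operatorname{Im}\chi(\omega(r))|+\int_{s\ge r}\big(|\operatorname{Im}(\sqrt Q\,dx)|-|\operatorname{Im}(\zeta\,dx)|\big),
$$
$$
\ell_r=d_r+\kappa_\omega(r)+\kappa_{\omega'}(r).
$$
By the triangle inequality, $\ell_r$ is non-increasing for large $r$. Its limit is $\ell(\omega,\omega')$.

**Proposition 3.2.** (i) $\limsup_{\epsilon\to0}\epsilon\log|W|\le\ell(\omega,\omega')$.

(ii) Let $r$ be large and $\ell_r-\ell_{r+1}<c_0$. Suppose that $\epsilon\log\|T_{r+1}\|\to d_{r+1}$, either as $\epsilon\to0$ or in density. Then $\ell(\omega,\omega')=\ell_{r+1}$, and $\epsilon\log|W|\to\ell(\omega,\omega')$ in the same sense.

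If $\ell(\omega,\omega')$ is finite, the inequality in (ii) holds for all large $r$. If it is $-\infty$, (i) already gives convergence.

*Proof.* Suppose that $f=f_\omega$ is asymptotic to $e^{-i\chi/\epsilon}e_1$; the other case is symmetric. The ratio $m=f_2/f_1$ satisfies
$$
\epsilon m'=2i\zeta m-A(1+m^2),\qquad \epsilon(\log f_1)'=-i\zeta+Am.\tag{3.4}
$$
The disc $|m|\le\frac12$ is invariant as we move inward along the tail. So $\epsilon\log|f|$ differs from $-|\operatorname{Im}\chi|$ by at most the integral of $|A|$ over the remaining tail, plus $O(\epsilon)$.

The eigenvector of $M$ that contracts in the inward direction has $|m|\ge2$. By (3.1), $f$ therefore grows at the full rate on every compact piece of the tail. Letting the far end of that piece tend to infinity, we get
$$
\epsilon\log|f_\omega(\omega(r))|\to\kappa_\omega(r).
$$
Together with (3.3), this proves (i).

For (ii), write $T_{r+1}=B'T_rB$, where $B$ and $B'$ are the transfer matrices over the two unit pieces. Let $\sigma,\sigma'$ be their norms, and let $\hat f,\hat f'$ be the unit vectors along $f_\omega(\omega(r))$ and $f_{\omega'}(\omega'(r))$.

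The Jost solutions grow at the full rate and $\det B=\det B'=1$. So, up to an error $O(1/\sigma)$, the matrix $B$ has rank one with range spanned by $\hat f$. Up to an error $O(1/\sigma')$, the matrix $B'$ has rank one with kernel spanned by $\hat f'$. Hence
$$
\|T_{r+1}\|\le \sigma\sigma'\,|\det(T_r\hat f,\hat f')|+C\|T_r\|\Big(\frac\sigma{\sigma'}+\frac{\sigma'}\sigma\Big).\tag{3.5}
$$
Let $h,h'\ge c_0$ be the heights of the unit pieces. The hypothesis says that
$$
d_{r+1}>d_r+h+h'-c_0>d_r+|h-h'| .
$$
By (3.2) and (3.3), the last term of (3.5) is exponentially smaller than the left side. This gives $\liminf\epsilon\log|W|\ge\ell_{r+1}$. Since $\ell(\omega,\omega')\le\ell_{r+1}$, part (i) completes the proof. ∎

## 4. Reflection coefficient

The main step is that a shortest path supplies progressive paths for almost every argument of $N$.

**Proposition 4.1.** Let $\Gamma$ be a shortest path in $D$ between two points $x,y$ that are not turning points. Suppose that the turning points on $\Gamma$ are simple. Then
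$$
d(x,y)=h(\Gamma)=\sum_j|\operatorname{Im}Z_j|,
$$
and $\epsilon\log\|T(x,y)\|\to d(x,y)$ in density. If no $Z_j$ is real, a progressive path of the same height joins $x$ to $y$, and the convergence holds as $\epsilon\to0$.

*Proof.* Suppose first that no $NZ_j$ is real. At a simple turning point the total angle of the metric is $3\pi$. The three level curves of $\operatorname{Im}(N\int\sqrt Q\,dx)$ through it cut out three sectors of angle $\pi$. The two pieces of $\Gamma$ that meet there make angles of at least $\pi$ on both sides, because $\Gamma$ is shortest. Neither lies on a level curve, so they lie in different sectors.

Any two of these sectors are adjacent. Measure the integral from the turning point and continue it across their common edge. Then $\operatorname{Im}(N\int\sqrt Q\,dx)$ is negative in one sector and positive in the other. We may therefore replace a short part of $\Gamma$ by a monotone broken line that crosses the common edge.

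Doing this at every turning point gives a path that is progressive for $N$ and has the same $h_N$. By (3.2),
$$
\log\|T\|=H(N)+O(1),\qquad H(N)=\sum_j|\operatorname{Im}(NZ_j)|,\tag{4.1}
$$
along every ray of the $N$-plane except finitely many. With (3.3), this proves the last assertion.

To reach the positive axis in general, put $v_X(w)=X^{-1}\log\|T|_{N=Xw}\|$. These functions are subharmonic and satisfy $0\le v_X\le C|w|$. By (4.1), they tend to $H(w)$ almost everywhere as $X\to\infty$.

Let $\varphi\ge0$ be a test function on $(0,\infty)$, and set
$$
I_X(q)=\int v_X(p+iq)\varphi(p)\,dp .
$$
Subharmonicity gives $I_X''\ge-\int v_X\varphi''\,dp\ge-C$ for $|q|\le1$. Bounded functions with this property that converge almost everywhere converge locally uniformly. Hence
$$
I_X(0)\to h(\Gamma)\int p\,\varphi(p)\,dp .
$$
On the other hand, (3.3) gives $v_X(p)\le p\,d(x,y)+o(1)$ on the support of $\varphi$, and $d(x,y)\le h(\Gamma)$. It follows that $d(x,y)=h(\Gamma)$ and that $v_X(p)\to p\,h(\Gamma)$ in $L^1(\varphi\,dp)$. This is convergence in density. ∎

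We have $Q=(\zeta+iA)(\zeta-iA)$. So a multiple turning point occurs only if $\lambda$ is a critical value of $-S'/2\pm iA$, or the value of $-S'/2$ at a zero of $A$. These values form a countable set.

Under (A2), shortest paths exist by the Hopf–Rinow theorem. Propositions 3.2 and 4.1 then show that, for all $\lambda$ outside a countable set and any two admissible rays,
$$
\epsilon\log|\det(f_\omega,f_{\omega'})|\to\ell(\omega,\omega')\quad\text{in density.}\tag{4.2}
$$

### 4.1. Proof of Theorem 2.2

Discard the real $\lambda$ for which $\zeta$ tends to $0$ in one of the sectors. The four edges are then admissible.

On a large circular arc from an edge to the real axis, $\operatorname{Im}\chi$ is monotone and the integral of $|A|$ tends to $0$ with the inverse radius. So the Jost solution of an edge keeps its asymptotic form along the neighbouring real half-axis, as in [FK, §4]. Therefore
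$$
|R|=\frac{|\det(f_{\omega_-},f_{\overline\omega_+})|}{|\det(f_{\omega_-},f_{\omega_+})|}.
$$
The squares of the numerator and the denominator add up to one, so their exponents are not both $-\infty$. The theorem follows from (4.2). ∎

## 5. Eigenvalues of complete data

From now on the two rays are the real half-axes.

**Lemma 5.1.** Assume (A1). If $\epsilon\log|a(\lambda,\epsilon)|\to\ell(\lambda)$ for almost every $\lambda$, then the convergence holds in $L^1_{\rm loc}(\mathbb C_+)$ and $\nu_\epsilon\to\nu$. The same is true for convergence in density. In either case the set $\{\ell=-\infty\}$ is polar.

*Proof.* The functions $u_\epsilon=\epsilon\log|a|$ are subharmonic and bounded above by $\int|A|$. For $\operatorname{Im}\lambda\ge4\sup_{\mathbb R}|A|$, the argument using (3.4) applies on the whole line and gives $u_\epsilon\ge-\int|A|$. So the family is precompact in $L^1_{\rm loc}$, and it suffices to prove convergence in measure. Taking Laplacians then gives $\nu_\epsilon\to\nu$.

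Convergence in measure is immediate in the first case. In the second, consider
$$
\int_{\mathbb C_+}|\arctan u_\epsilon-\arctan\ell|\,e^{-|\lambda|^2}d^2\lambda .
$$
By dominated convergence, its mean over $1/\epsilon\in(0,X)$ tends to $0$. So it tends to $0$ in density.

Finally, $\ell$ is an infimum of continuous functions and equals a subharmonic function almost everywhere. It therefore dominates that function everywhere, which proves the last assertion. ∎

### 5.1. Proof of Theorem 2.3

Part (i) follows from (4.2) and Lemma 5.1.

For (ii), let $\lambda_0$ be a point at which the metric is complete, all turning points are simple, and $\ell$ is finite. These conditions fail only on a polar set. Fix a large $r$ with $\ell_{r-1}-\ell_r<c_0$ at $\lambda_0$.

Let $K$ be a closed ball about $0$ in the metric at $\lambda_0$, with radius much larger than the length of $[-r,r]$. It is compact. For $\lambda$ near $\lambda_0$, the distance from $0$ to $\partial K$ changes little. So shortest paths between $\pm r$, and between $\pm(r-1)$, exist and stay in $K$. The turning points in $K$ remain simple and depend holomorphically on $\lambda$.

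These paths have bounded length, and their straight pieces cannot wind around a turning point. Their Euclidean lengths are therefore bounded. Moreover, their integrals $Z_j(\lambda)$ belong to a finite family of holomorphic functions.

The height of a path of bounded Euclidean length in $K$ is uniformly continuous in $\lambda$. By Proposition 4.1, $d_r$ and $d_{r-1}$ are thus continuous near $\lambda_0$, and the inequality $\ell_{r-1}-\ell_r<c_0$ persists. Proposition 3.2 gives $\ell=\ell_r$ near $\lambda_0$, which is (2.3).

The integral in (2.3) is harmonic in $\lambda$. So $\ell$ is continuous near $\lambda_0$ and agrees at each point with one of finitely many harmonic functions. It is harmonic away from the curves on which two distinct members of this family coincide. In a smaller neighbourhood these curves form finitely many analytic arcs. Let $E$ be the complement of the union of all such neighbourhoods. It is closed and polar, and (ii) follows.

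For (iii), choose $r$ so that no integral from $\pm r$ to a turning point is real at $\lambda_0$. This excludes only countably many $r$, because the real tails are transversal to the Stokes curves. A single horizontal piece from $-r$ to $r$ cannot occur for large $r$, since $d_r\to\infty$.

Now no member of our finite family is a real constant. Add to the arcs the curves $\operatorname{Im}Z_j=0$. At a point off these curves, Proposition 4.1 gives convergence as $\epsilon\to0$, and Lemma 5.1 applies.

At such a point the progressive path constructed in Proposition 4.1 is strictly transversal, so it remains progressive for nearby $\lambda$. The estimates leading to (3.5) are locally uniform in $\lambda$. Hence $a$ has no zero near that point when $\epsilon$ is small. ∎

## 6. Eigenvalues of data analytic in a strip

Assume (A3), with $A=A_0+\eta G$. We use two facts about this Gaussian law.

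First, by Plancherel's theorem, its Cameron–Martin space $\mathcal H$ contains every $g\in\mathcal B$ for which $e^{x^2}g$ is bounded in $D$ and has boundary values in the Sobolev space $H^4$. The norm $\|g\|_{\mathcal H}$ is at most a constant times the $H^4$ norm of these boundary values.

Second, on affine subspaces parallel to a finite-dimensional subspace of $\mathcal H$, the conditional laws are standard Gaussians for the norm of $\mathcal H$ [Bo].

We write $g^*(x)=\overline{g(\bar x)}$.

### 6.1. Existence of taut paths

Call $\lambda$ *ordinary* for $A$ if:

- the turning points in $\overline D$ are simple and interior;
- $\zeta\ne0$ on $\partial D$;
- $\operatorname{Im}Q'\ne0$ at every point of $\partial D$ where $Q>0$.

For each $A\not\equiv0$, almost every $\lambda$ is ordinary. Indeed, the first two conditions exclude a countable set and finitely many curves. The third follows from Sard's theorem. The equation $Q(x,\lambda)=k^2$ defines $\lambda$ locally as a $C^1$ function of $(x,k)\in\partial D\times(0,\infty)$, and its Jacobian vanishes exactly where $\operatorname{Im}Q'=0$.

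A *connection* is a simple horizontal arc whose interior lies in $D$ and avoids the turning points. Each of its endpoints must be a turning point, a point of $\partial D$ where $Q>0$, or an integer.

**Lemma 6.1.** Fix $\lambda\in\mathbb C_+$ with $S'\not\equiv-2\operatorname{Re}\lambda$. With probability zero, $\lambda$ is ordinary and a connection exists.

*Proof.* Let $\gamma$ be a connection for an amplitude $A$ for which $\lambda$ is ordinary. When $A$ varies, the endpoints continue as $C^1$ functions of $A$, and so does $Z=\int_\gamma\sqrt Q\,dx$. Nearby connections with endpoints of the same kind exist only where $\operatorname{Im}Z=0$. By separability, countably many such neighbourhoods cover all cases. It therefore suffices to show that $\operatorname{Im}Z$ has a non-zero derivative in some direction $g\in\mathcal H$.

The motion of the endpoints does not contribute to this derivative, because $\sqrt Q$ is zero or real at the moving endpoints. With $f=A/\sqrt Q$, the derivative is
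$$
\operatorname{Im}\int_\gamma fg\,dx=\frac1{2i}\Big(\int_\gamma fg\,dx-\int_{\bar\gamma}f^*g\,dx\Big).
$$
Suppose that it vanishes for every $g$ equal to $e^{-2x^2}$ times a real polynomial. By linearity and Runge's theorem,
$$
\Phi(y)=\int_\gamma\frac{f\,dx}{x-y}-\int_{\bar\gamma}\frac{f^*\,dx}{x-y}
$$
then vanishes outside $\overline D$.

The function $\Phi$ is holomorphic off $\gamma\cup\bar\gamma$. It jumps by $\pm2\pi if$ across $\gamma$ and by $\pm2\pi if^*$ across $\bar\gamma$. A simple arc does not separate the plane. So there is a path through $D$, starting and ending outside $\overline D$, that crosses $\gamma$ exactly once. We choose it transversal to both arcs and avoiding the zeros of $Q$ and $Q^*$.

Following $\Phi$ along this path gives $f\equiv nf^*$ for suitable branches and some integer $n$. Hence $Q^*\equiv n^2Q$. On the real axis $|Q^*|=|Q|$, so $Q$ is real there. But on the real axis $\operatorname{Im}Q=\operatorname{Im}\lambda\,(2\operatorname{Re}\lambda+S')$, a contradiction. ∎

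**Lemma 6.2.** If $\lambda$ is ordinary and there is no connection, then for every large integer $r$ a taut path joins $-r$ to $r$.

*Proof.* By (A3), $|Q|$ is bounded below near infinity. So there is a shortest path $\Gamma$ from $-r$ to $r$ in $\overline D$.

Away from the turning points, in the coordinate $\int\sqrt Q\,dx$, it is locally a shortest path in a plane domain with $C^2$ boundary. It is therefore of class $C^1$, straight off the boundary, and tangent to the boundary wherever it meets it. No straight piece is horizontal, since that piece would be a connection.

So $\Gamma$ can be horizontal only at points $x_*\in\partial D$ with $Q(x_*)>0$. There are finitely many of these on $\Gamma$, and at each of them the boundary has non-zero curvature in the flat coordinate. The domain cannot be strictly convex there, for a chord would shorten $\Gamma$. Thus $x_*$ is a contact.

Near a contact, no chord between two boundary points lies in the domain. A straight piece ending at $x_*$ would be horizontal. Hence $\Gamma$ runs along $\partial D$ near $x_*$.

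Finally, move $\Gamma$ off its turning points as in the proof of Proposition 4.1. The resulting path is taut. ∎

### 6.2. Coupling at a contact

At a contact the dominant and recessive solutions are exchanged. If the data continue analytically beyond the contact, the transfer matrix is exponentially smaller than the bound (3.2). The next lemma shows that, almost surely, only a power of $N$ is lost.

**Lemma 6.3.** Fix $\lambda$ and a segment $I=[x_1,x_2]\subset\partial D$. Let $\mathcal U$ be the set of amplitudes for which $Q$, $\zeta$ and $\operatorname{Im}(\sqrt Q)'$ do not vanish on $I$, and the interior of $I$ contains a contact. Almost surely, if $A\in\mathcal U$, then
$$
\|T(x_1,x_2)\|\ge N^{-16}e^{Nh(I)}\qquad\text{for all large real }N.
$$

*Proof.* We take $I$ in the upper boundary; the lower one is symmetric. The set $\mathcal U$ is a countable union of bounded sets $\mathcal V$ on which its defining conditions hold uniformly. Fix one of them. All constants below depend only on $\mathcal V$, $I$, $\lambda$, $S$ and the Gaussian law.

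*Step 1: a resonant perturbation.* Let $A\in\mathcal V$ have the contact $x_*$. Take $\sqrt Q(x_*)>0$ and put $z(x)=\int_{x_*}^x\sqrt Q$. Then $\operatorname{Im}z\ge0$ on $I$, and $h(I)=\operatorname{Im}z(x_1)+\operatorname{Im}z(x_2)$.

Choose $x_0\in I$ and $k>0$ from fixed grids of mesh $1/N$, with $|x_0-x_*|\le1/N$ and $|k-2\sqrt Q(x_*)|\le1/N$. There are $O(N^2)$ possible choices. Put
$$
p(x)=\exp\big(-iNk(x-x_0)-c_1N(x-x_0)^2\big),
$$
where the constant $c_1>0$ is so small that $4\rho c_1\le k$. In $\overline D$ we have
$$
|p(x)|\le\exp\Big(-c_1N(\operatorname{Re}(x-x_0))^2-\tfrac12kN(\rho-\operatorname{Im}x)\Big).
$$
For $\xi\in\mathbb C$ let $g_\xi=\xi p+\bar\xi p^*$. This function is real on $\mathbb R$, and $\|g_\xi\|_{\mathcal H}\le CN^4|\xi|$. On $I$ we have $p^*=O(e^{-cN})$.

*Step 2: its effect on the transfer matrix.* With $P$ as in Lemma 3.1, define
$$
F(\xi)=e^{iN(z(x_1)+z(x_2))}\Big(P(x_2)^{-1}\,T_{A+\xi p}(x_1,x_2)\,P(x_1)\Big)_{21}.
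$$
Here $z$ and $P$ belong to the unperturbed $A$. The function $F$ is holomorphic. By (3.2) and Duhamel's formula, $|F|\le C$ for $|\xi|\le1/N$.

Differentiating and using (3.1) on each side of the point of integration, we get
$$
F'(0)=N\int_Ip(x)\big(e^{2iNz(x)}\beta(x)+O(1/N)\big)\,dx,\qquad \beta=(P^{-1}JP)_{21}.
$$
If $\beta$ vanished, the first column of $P$ would be an eigenvector of both $J$ and $M$. Since $\zeta\ne0$, it would also be an eigenvector of $\sigma_3$, which is impossible. So $|\beta|\ge c$.

Substitute $x=x_*+N^{-1/2}y$ and use dominated convergence. This gives, uniformly on $\mathcal V$,
$$
N^{-1/2}|F'(0)|-\Big|\beta(x_*)\int_{\mathbb R}e^{(iz''(x_*)-c_1)y^2}dy\Big|\longrightarrow0 .
$$
Thus $|F'(0)|\ge c\sqrt N$. Cauchy's estimate gives $|F''|\le CN^2$ for $|\xi|\le1/(2N)$. For large $N$ it follows that
$$
|F(\xi)-F(\xi')|\ge|\xi-\xi'|\qquad\text{when }|\xi|,|\xi'|\le N^{-2}.\tag{6.1}
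$$

*Step 3: the probability of cancellation.* Let $\delta=C'N^{-16}$, with $C'$ fixed. Let $\mathcal E_N$ be the set of $A\in\mathcal V$ with $\|T(x_1,x_2)\|\le\delta e^{Nh(I)}$.

For $|\xi|\le N^{-2}$, replacing $A$ by $A+g_\xi$ changes $Nh(I)$ by $O(1)$. Replacing $\xi p$ by $g_\xi$ changes $F$ by an exponentially small amount. So $A+g_\xi\in\mathcal E_N$ implies $|F(\xi)|\le C\delta$. By (6.1), these $\xi$ fill an area of at most $C\delta^2$.

Fix one choice of $p$, and consider the part of $\mathcal E_N$ associated with it. On a plane parallel to $\{g_\xi\}$, this part has bounded diameter in $\xi$, because $\|g_\xi\|\ge|\xi|/2$. It is therefore covered by $O(N^4)$ discs of radius $N^{-2}$ centred at its own points. The conditional density of $\xi$ is $O(N^8)$. Summing over the choices of $p$, we obtain
$$
\mathbb P(\mathcal E_N)\le CN^{2+4+8}\delta^2\le CN^{-18}.
$$

By Duhamel's formula, $e^{-Nh(I)}T(x_1,x_2)$ has a bounded derivative in $N$. So it suffices to exclude $\mathcal E_N$, with a suitable $C'$, for $N$ in a net with $j^{16}$ equally spaced points in each interval $[j,j+1]$. The probabilities over this net have a finite sum, and the Borel–Cantelli lemma applies. ∎

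### 6.3. Proof of Theorem 2.5

By Fubini's theorem, almost surely the following hold for almost every $\lambda$: it is ordinary, there is no connection, and the conclusion of Lemma 6.3 holds for all segments whose endpoints have rational real parts. Fix such an amplitude and such a $\lambda$.

Let $\Gamma$ be any taut path from $x$ to $y$. Cut it at each contact, and at the endpoints of a short rational segment around each contact. The pieces $\Gamma_1,\dots,\Gamma_n$ are progressive and have positive heights. By (3.2), their transfer matrices satisfy
$$
T_j=\|T_j\|\big(u_jw_j^{\mathsf T}+O(e^{-cN})\big),\qquad \|T_j\|\asymp e^{Nh(\Gamma_j)},
$$
with unit vectors $u_j,w_j$.

The union of two consecutive pieces is either progressive or a segment to which Lemma 6.3 applies. In both cases $|w_{j+1}^{\mathsf T}u_j|\ge cN^{-16}$. Multiplying the matrices, as in the avalanche principle of [GS], gives
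$$
\|T(x,y)\|\ge cN^{-16n}e^{Nh(\Gamma)} .
$$
With (3.3), we conclude that
$$
d(x,y)=h(\Gamma),\qquad \epsilon\log\|T(x,y)\|\to d(x,y).\tag{6.2}
$$
Lemma 6.2, Proposition 3.2 and Lemma 5.1 now give (i).

For (ii), note that transversality and non-degenerate contacts persist when $\lambda$ moves slightly. The contacts merely slide along $\partial D$. So the regular points form an open set.

For almost every $\lambda$, $\ell$ is finite, and Proposition 3.2 gives $\ell=\ell_r$ for a large integer $r$. Continue the taut path of Lemma 6.2 along the real tails. It cannot turn back across the Stokes curve at $r$ or at $-r$, since then $\ell_{r'}<\ell_r$ for $r'$ slightly larger than $r$. So the extended path is taut, and $\lambda$ is regular.

Near a regular point, (6.2) shows that $\ell$ is almost everywhere the renormalised height of one fixed path. A segment $I=[x_1,x_2]$ around a contact contributes
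$$
\operatorname{Im}z(x_1)+\operatorname{Im}z(x_2)-2\min_I\operatorname{Im}z,\qquad z(x)=\int_{x_1}^x\sqrt Q .
$$
Apart from these minima, all contributions are harmonic in $\lambda$.

For fixed $x$, the function $Y=\operatorname{Im}z$ is harmonic in $\lambda$. Implicit differentiation at the minimum gives
$$
\Delta\big(-2\min_IY\big)=\frac{2|\nabla_\lambda Y_x|^2}{Y_{xx}}=\frac{2|\zeta|^2/Q}{|\operatorname{Im}Q'|/(2\sqrt Q)} .
$$
Dividing by $2\pi$ and summing over the contacts gives (2.4). ∎

### 6.4. Proof of Corollary 2.6

For real $x$, we have $Q\ge0$ exactly when $S'(x)=-2\operatorname{Re}\lambda$ and $|A_0(x)|\ge\operatorname{Im}\lambda$.

Choose $\lambda_0$ as follows. Let $-2\operatorname{Re}\lambda_0$ be a regular value of $S'$, attained at a point where $|A_0|>\operatorname{Im}\lambda_0$. Let $\operatorname{Im}\lambda_0>0$ differ from $|A_0|$ at all points where this value is attained.

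Then there are no real turning points. The real axis is transversal to the Stokes curves except at a finite, non-empty set of points $x_j$. At these points $Q>0$ and $\operatorname{Im}Q'=S''\operatorname{Im}\lambda_0\ne0$.

Near $x_j$, choose the branch with $\operatorname{Im}(\sqrt Q)'>0$, and let $\pm$ be the sign of $\sqrt Q(x_j)$. Fix a small $\delta>0$. Replace $[x_j-2\delta,x_j+2\delta]$ by the broken line with vertices
$$
x_j-2\delta,\qquad x_j-\delta\pm i\rho,\qquad x_j+\delta\pm i\rho,\qquad x_j+2\delta .
$$
If $\rho$ is much smaller than $\delta^2$, the two slanted sides are transversal to the Stokes curves. The middle side contains exactly one horizontal point. This point is a contact, and $\zeta\ne0$ there.

The resulting path is taut, and it remains so for $A$ near $A_0$ in $\mathcal B$. Thus $\lambda_0$ is regular and the sum (2.4) is positive near it. Theorem 2.5 completes the proof. ∎

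## 7. Consequences for the focusing nonlinear Schrödinger equation

The eigenvalues of $L$ are constants of the motion (1.1). So $\nu$ describes the soliton content of the solution at all times. For complete data, Theorems 2.2 and 2.3 give the exponential order of the reflection coefficient and the distribution of the solitons, without any numerical input.

For other analytic data, the method of soliton ensembles meets an obstruction at its first step. Take $A_0=S=\operatorname{sech}2x$. By Theorem 2.3, its limiting eigenvalue distribution is carried by arcs, apart from a set of capacity zero. By Corollary 2.6, there are arbitrarily small analytic perturbations of $A_0$, independent of $\epsilon$, for which a positive proportion of the eigenvalues spreads over a disc. No ensemble supported on a fixed finite union of arcs has this limiting distribution.

Our results have three limits. They do not describe eigenvalues that approach the real axis. For an individual analytic datum that is neither complete nor typical, they give in general only the upper bound of Proposition 3.2. Finally, they concern the direct problem, and we make no claim about the asymptotics of $\psi$ itself.
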